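\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\def\cz{{\mathbb C}}
\def\rz{{\mathbb R}}
\def\gz{{\mathbb Z}}
\def\pr{{\mathbb P}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\pf}{\noindent{\em Proof. }}
\newcommand{\qed}{{{\hfill$\diamond$}\vspace{1.5ex}}}

\title{On hyperelliptic Lefschetz fibrations\\ of positive signature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We show that hyperelliptic Lefschetz fibrations over the sphere can have
positive signature. In genus $10$ and in every large genus all signatures
occur, and there are examples with $c_1^2/c_2$ tending to $11/4$. Along
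with the signature one can prescribe the fundamental group, within a
class that has every finitely presented group among its subgroups.
\end{abstract}

\tableofcontents
\vspace{4ex}

\addcontentsline{toc}{section}{Introduction}
\noindent
{\Large\bf Introduction}
\vspace{1.5ex}

\noindent
By a \emph{symplectic Lefschetz fibration (SLF)} we mean a map from a
closed oriented four-manifold $M$ to $S^2$ whose critical points lie in
distinct fibers and are modelled on $(z,w)\mapsto zw$ in oriented
charts. It is \emph{hyperelliptic} if its monodromy commutes with a
hyperelliptic involution of the fiber. All fibrations constructed here
are relatively minimal and have a section.

Siebert and Tian \cite{ST1} described hyperelliptic SLF's as double
covers of rational surfaces. If no fiber is reducible, a non-trivial one
is simply connected and has negative signature, and they conjectured that
it is holomorphic. They proved this in genus $2$ for transitive monodromy
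\cite{ST2}; for the recent solution of the underlying isotopy problem
see \cite{LLS}. The present paper asks how much of this rigidity is left
when reducible fibers are allowed.

For the signature the question goes back to Ozbagci \cite[\S3]{Oz}. He
showed that hyperelliptic SLF's of genus at most $3$ have negative
signature, and asked for the least genus of a (hyperelliptic) SLF of
positive signature. Baykur and Hamada \cite{BH} found the first SLF's of
positive signature, and pointed out that theirs are not hyperelliptic.
The hyperelliptic complex surfaces of positive index of Xiao and Chen
\cite{Xi,Ch} come with fibrations that are not of Lefschetz type. To our
knowledge no hyperelliptic SLF of positive signature was known in any
genus.

We construct one of genus $10$. We also construct one in each large
genus $g$ with signature asymptotic to $g^2$ and Euler number asymptotic
to $4g^2$, and we deduce that all signatures occur in these genera
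(Theorem~\ref{signature}). The tool is a procedure that turns a
hyperelliptic fibration over a base of any genus into one over $S^2$,
with little change in the characteristic numbers
(Theorem~\ref{transfer}).

General SLF's realize all finitely presented groups \cite{ABKP,Ko2}.
Hyperelliptic ones do not, because the involution inverts a set of
generators. We show that up to central extensions this is the only
restriction, whatever the signature (Theorem~\ref{groups} and
Corollary~\ref{cor.groups}). We do not obtain the optimal genus, the
optimal ratio $c_1^2/c_2$, or an exact list of groups.


\section{Hyperelliptic fibrations and braids}
Let $D$ be a disk with $N=2g+2$ marked points, $g\ge2$. We view the
braid group $B(D)$ as its mapping class group relative to the boundary.
For a subdisk $U$ whose boundary avoids the marked points, $|U|$ denotes
the number of marked points in $U$ and $B(U)\subset B(D)$ the group of
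braids supported in $U$. The right-handed twist $T_U$ along $\partial U$
is central in $B(U)$, and trivial if $|U|\le1$. Half-twists are always
right-handed.

\begin{definition}\rm
A \emph{letter} is either a half-twist along an arc joining two marked
points, or an element $T_U^2$ with $|U|$ odd and $3\le|U|\le N-3$. In
the second case we call $|U|$ its \emph{size}. A \emph{word of degree
$k$} is a factorization of $T_D^k$ into letters.
\end{definition}

The double cover of $D$ branched at the marked points has genus $g$ and
two boundary circles. A half-twist lifts to the Dehn twist along a
non-separating curve. A letter of size $2h+1$ lifts to the Dehn twist
along a curve that cuts off genus $h$, and $T_D$ lifts to the product of
the two boundary twists. After capping the boundary, a word therefore
defines a hyperelliptic SLF $M\to S^2$ with a section. Concatenation of
words corresponds to fiber sum. As $T_D$ is central, a conjugate of a
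word is again a word.

\begin{lemma}\label{numbers}
Suppose a word of degree $k$ has $\mu$ letters, namely $\mu_0$
half-twists and letters of sizes $m_i=2h_i+1$. Then the Euler number of
$M$ is $e(M)=4-4g+\mu$, and the signature is
\begin{eqnarray}
\tau(M)&=&-\frac{g+1}{2g+1}\,\mu_0+
  \sum_i\Big(\frac{4h_i(g-h_i)}{2g+1}-1\Big)\label{endo}\\
&=&-2k(g+1)^2+\sum_i(m_i^2-2)\,.\label{sig}
\end{eqnarray}
\end{lemma}
\pf
The first formula is standard, and (\ref{endo}) is Endo's formula
\cite{En}. Comparing exponent sums in $B(D)$ gives
$\mu_0+\sum_i2m_i(m_i-1)=kN(N-1)$, and eliminating $\mu_0$ gives
(\ref{sig}). See also \cite[Thm.~3.1]{ST1}.
\qed

To describe the fundamental group write $D^*$ for $D$ minus the marked
points, and similarly for other disks. We put the base point on
$\partial D$. The \emph{relator} of a half-twist is the boundary of a
neighbourhood of its arc, which is a product $xx'$ of meridians of the
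two end points. The relator of $T_U^2$ is $(\partial U)^2$. Let $W(M)$
be the quotient of $\pi_1(D^*)$ by the squares of the meridians, by
$\partial D$, and by the relators of the letters of the word. Its
\emph{even} subgroup is the kernel of the map to $\gz/2\gz$ that sends
all meridians to the generator.

\begin{lemma}\label{pi1}
The group $\pi_1(M)$ is the even subgroup of $W(M)$. Every letter of the
word induces the identity on $W(M)$.
\end{lemma}
\pf
Dividing only by the squares and by $\partial D$ gives the orbifold
group of $\Sigma/\iota$, where $\Sigma$ is the fiber and $\iota$ its
involution. The even subgroup is $\pi_1(\Sigma)$, and the relators
represent the vanishing cycles. These curves are $\iota$-invariant, so
their normal closure in $\pi_1(\Sigma)$ is normal in the orbifold group.
Since there is a section, the quotient of $\pi_1(\Sigma)$ by it is
$\pi_1(M)$, see \cite[Ch.~8]{GS}.

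In a suitable basis of meridians a half-twist sends $x\mapsto xx'x^{-1}$,
$x'\mapsto x$ and fixes the other elements, and $x=x'$ in $W(M)$.
Likewise $T_U^2$ conjugates the basis elements in $U$ by
$(\partial U)^{\pm2}$ and fixes the others.
\qed

Two elementary facts will be used repeatedly. First, in terms of the
Artin generators, the \emph{standard word}
$(\sigma_1\cdots\sigma_{N-1})^N$ has degree $1$ and signature
$-2(g+1)^2$. Its relators identify all meridians, so any word containing
it defines a simply connected manifold. Second, if $U'\subset U$ and
$|U'|=|U|-1$, then $T_UT_{U'}^{-1}$ moves one point around the others
and is a product of $2|U'|$ half-twists. Hence
\begin{equation}\label{shrink}
T_U^2\ =\ T_{U'}^2\cdot\big(\mbox{a product of $4|U'|$ half-twists}\big)\,.
\end{equation}


\section{From a base of higher genus to the sphere}
Put $m=g+1$, so that $N=2m$. Let $U_1\subset D$ be a disk containing
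half of the marked points, and write $T_1=T_{U_1}$. The next theorem
trades commutators in $B(U_1)$ for half-twists in $B(D)$.

\begin{theorem}\label{transfer}
Suppose that $T_1^{2j}=wv$ in $B(U_1)$, where $w$ is a product of $b$
commutators and $j\le2b+2$. Then
\[
T_D^{\,b+1}\ =\ P\cdot v\cdot(T_1^2)^{2b+2-j}\,,
\]
where $P$ is a product of $(2b+2)m$ half-twists.
\end{theorem}

We need two preparations. The first is a model for $D$. Let $D$ and
$D_0$ be unit disks and $\kappa:D\to D_0$ the map $z\mapsto z^2$. Choose
consecutive points $c_1,\ldots,c_m$ on a short arc of the circle of
radius $1/2$ in $D_0$, and let $U$ be a thin disk around this arc. We
mark the points of $\kappa^{-1}\{c_1,\ldots,c_m\}$ and write
$\kappa^{-1}(U)=U_1\cup U_2$ and $T_2=T_{U_2}$. For $a\in B(U_1)$ let
$a'\in B(U_2)$ be its copy under $z\mapsto-z$. Let $h_k$ be the
half-twist along the segment $\kappa^{-1}[0,c_k]$.

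\begin{lemma}\label{swap}
Number the $c_k$ in the appropriate direction and put
$L=h_1\cdots h_m$. Then $LaL^{-1}=a'$ and $La'L^{-1}=a$ for all
$a\in B(U_1)$, and
\begin{equation}\label{MCK}
T_D\ =\ L^2\,T_1^2\,T_2^2\,.
\end{equation}
\end{lemma}
\pf
Let $A_k$ be the twist along the boundary of a neighbourhood of
$[0,c_k]$. In the pure braid group of $(D_0;0,c_1,\ldots,c_m)$ we have
the usual relation $A_1\cdots A_m=T_{D_0}T_U^{-1}$, since both sides
move $0$ once around all the $c_k$. Lift it to $D$, always taking the
lift that is the identity on $\partial D$. Then $A_k$ lifts to $h_k$ and
$T_U$ to $T_1T_2$. The lift $\Delta$ of $T_{D_0}$ equals $z\mapsto-z$
outside a collar, and $\Delta^2=T_D$. Thus $L=\Delta T_1^{-1}T_2^{-1}$.
Conjugation by $\Delta$ exchanges $a$ and $a'$, while $T_1T_2$ commutes
with $\Delta$, $a$ and $a'$. The assertions follow.
\qed

For odd $m$ the right-hand side of (\ref{MCK}) is a word of degree $1$
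and signature $-4$, which we denote by $K$. It is a braid form of the
relation of Matsumoto, Cadavid and Korkmaz \cite{Ma,Ca,Ko1}.

The second preparation shows that conjugates of $L$ can take the place
of commutators. It is the algebraic counterpart of viewing a surface of
genus $b$ as a double cover of $S^2$ with $2b+2$ branch points.

\begin{lemma}\label{handles}
Let $H\subset B(U_1)$ be a subgroup, $w$ a product of $b$ commutators
in $H$, and $c$ a central element of $H$. Then
$w\,c\,(c')^{-1}L^{2b+2}$ is a product of $2b+2$ elements $aLa^{-1}$
with $a\in H$.
\end{lemma}
\pf
The groups $B(U_1)$ and $B(U_2)$ commute with each other and with $L^2$.
By Lemma~\ref{swap} we have $aLa^{-1}=a(a')^{-1}L$. Hence for $x,y\in H$
\[
(xLx^{-1})(y^{-1}Ly)\ =\ (xy)\,\big((yx)'\big)^{-1}L^2\,.
\]
Two conjugate elements $p,q$ of $H$ can be written as $p=xy$ and $q=yx$.
So $p(q')^{-1}L^2$ is a product of two $H$-conjugates of $L$.

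A commutator is an element times the inverse of one of its conjugates.
Moving these inverses to the right only conjugates them further, so
\[
w\ =\ p_1\cdots p_b\ q_1^{-1}\cdots q_b^{-1}
\]
with $q_i$ conjugate to $p_i$ in $H$. Put
$p_{b+1}=q_{b+1}=q_1^{-1}\cdots q_b^{-1}c$. Then
\[
\prod_{i=1}^{b+1}p_i\,(q_i')^{-1}L^2\ =\ w\,c\,(c')^{-1}L^{2b+2}\,.
\]
\qed

\noindent
{\em Proof of Theorem~\ref{transfer}.}\ \
Apply Lemma~\ref{handles} with $H=B(U_1)$ and $c=T_1^{-2b-2}$. It shows
that
\[
P\ :=\ w\,T_1^{-2b-2}\,T_2^{2b+2}\,L^{2b+2}
\]
is a product of $(2b+2)m$ half-twists. By (\ref{MCK}) we have
$P=w\,T_1^{-4b-4}\,T_D^{\,b+1}$. Therefore
$T_D^{\,b+1}=Pw^{-1}T_1^{4b+4}=P\,v\,T_1^{4b+4-2j}$.
\qed

\begin{remark}\rm
Let $m$ be odd and $v$ a product of letters. The hypothesis of the
theorem is then the monodromy relation of a hyperelliptic Lefschetz
fibration $Y$ of genus $g/2$ over a surface of genus $b$. For the
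resulting SLF $M$, the formulas for the Euler number and the signature
give
\[
e(M)=e(Y)+8b+4-j\,,\qquad \tau(M)=\tau(Y)-4b-4+j\,.
\]
The corrections do not depend on $g$, which is why the construction is
efficient in large genus.
\qed
\end{remark}


\section{Signatures of hyperelliptic SLF's}
This section is devoted to our main result.

\begin{theorem}\label{signature}
\begin{enumerate}
\item There is a hyperelliptic SLF of genus $10$ with $585$ singular
fibers and signature $7$.
\item For every large $g$ there is a hyperelliptic SLF $M_g$ of genus
$g$ with
\[
\tau(M_g)=g^2+O(g^{3/2})\,,\qquad e(M_g)=4g^2+O(g^{3/2})\,.
\]
In particular $c_1^2(M_g)/c_2(M_g)\to11/4$.
\item For $g=10$ and for all sufficiently large $g$, every integer is
the signature of infinitely many simply connected hyperelliptic SLF's of
genus $g$.
\end{enumerate}
\end{theorem}

The input for Theorem~\ref{transfer} will be a configuration of sections
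of a ruled surface that has only triple points, lying in few fibers. It
is a quotient of a configuration of elliptic curves of the kind used by
Hirzebruch \cite{Hi}. We then turn the triple points into infinitely
close triple points by a base change. Using such points to raise the
signature of a double cover is classical \cite{Pe,Ch}.

Let $\omega=e^{2\pi i/3}$ and $E=\cz/\gz[\omega]$. The derivative
$f=\wp':E\to\pr^1$ of the Weierstrass function is the quotient map for
multiplication by $\omega$. Its only pole is a triple pole at $0$. Let
$\Lambda\subset E$ be an $\omega$-invariant subgroup of even order $n$.
Put
\[
S=\{s\in E\mid(1-\omega)s\in\Lambda\}\,,\qquad
\Gamma_c=\{(s,f(s+c))\}\subset E\times\pr^1\quad(c\in\Lambda)\,.
\]
The set $S$ contains $\Lambda$ and has $3n$ elements.

\begin{lemma}\label{triple}
Any two of the $\Gamma_c$ meet in six points. All intersection points
are ordinary triple points of $\bigcup_c\Gamma_c$ and lie in
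$S\times\cz$. There are $n(n-1)$ of them, with $3(n-1)$ on each
$\Gamma_c$.
\end{lemma}
\pf
For $c\ne d$ the curves $\Gamma_c$ and $\Gamma_d$ meet over $s$ iff
$s+d=\omega^{\pm1}(s+c)$. For a solution, $z=s+c$ is not fixed by
$\omega$, because $c\ne d$. So the two signs give disjoint sets of three
solutions each, and $f(z)\ne\infty$, $f'(z)\ne0$. The equation implies
$s\in S$, so $s+\Lambda$ is $\omega$-invariant. Hence exactly three of
the curves pass through $(s,f(z))$, corresponding to $z$, $\omega z$ and
$\omega^2z$. Their slopes $f'(\omega^iz)=\omega^{-i}f'(z)$ are distinct.
The two counts follow.
\qed

We recall the local braid monodromy of a union of graphs. Let
$\phi_1,\ldots,\phi_l$ be distinct germs of holomorphic functions of
$u$, and let $u$ run once around $0$. The braid traced by the
$\phi_i(u)$ is a product of commuting twists $T_U$. There is one for
each $r\ge1$ and each congruence class of the $\phi_i$ modulo $u^r$,
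with $U$ enclosing exactly the strands of that class. This follows by
induction: subtracting one function from all others does not change the
braid, and multiplying all of them by $u$ multiplies it by the full
twist $T$. The latter rule also takes care of poles.

\begin{proposition}\label{relations}
Let $b=3n/2+1$. There are relations $T^{2j}=wv$ in the following pure
braid groups, where $T$ is the full twist, $w$ is a product of $b$
commutators, and $v$ is a product of elements $T_U^2$.
\begin{enumerate}
\item[{\rm(i)}] On $n-1$ strands, with $j=3n-9$. Here $v$ has
$(n-1)(n-3)$ \emph{small} factors with $|U|=3$, and $3(n-1)$
\emph{large} factors with $|U|=n-3$.
\item[{\rm(ii)}] On $n$ strands, with $j=3n$. Here $v$ has $n(n-1)$
small factors with $|U|=3$, and $3n$ large factors with $|U|=n-1$.
\end{enumerate}
Each strand lies inside at most $3n$ of the small disks and outside at
most six of the large disks.
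\end{proposition}
\pf
As $|S|$ is even, there is a double cover $C\to E$ branched along $S$.
It has genus $b$. We identify $S$ with its preimage and use coordinates
$u$ with $u^2=s-s_0$ at the points $s_0\in S$.

(ii) The functions $\phi_c=f(s+c)$ have finite and pairwise distinct
values on $C\setminus S$. They define a representation of
$\pi_1(C\setminus S)$ in the pure braid group. So a product of $b$
commutators times the local monodromies at the points of $S$ is trivial.
The three functions through a triple point agree modulo $u^2$ and are
pairwise different modulo $u^3$. Thus each triple point contributes one
small factor. At $s_0=-c\in\Lambda$ the function $\phi_c$ has a pole of
order six. Multiplying all functions by $u^6$, we find the additional
contribution $T^{-6}(T_U^2)^3$, where $U$ contains all strands except
$\phi_c$. Collecting the central factors $T^{-6}$ gives (ii).

(i) Use instead the functions $\psi_c=1/(\phi_c-\phi_0)$, $c\ne0$. Where
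$\phi_0$ is finite this is a holomorphic change of coordinate on
$\pr^1$, which preserves orders of contact. Each of the $(n-1)(n-3)$
triple points off $\Gamma_0$ again contributes a small factor. At each
of the $3(n-1)$ triple points on $\Gamma_0$, two of the $\psi_c$ have
double poles with different leading coefficients. Multiplying by $u^2$
gives the contribution $T^{-2}T_U^2$, where $U$ contains the other $n-3$
strands.

It remains to consider $s_0=0$, where all $\psi_c$ vanish to order six.
Since $\psi_c-\psi_d=(\phi_d-\phi_c)\psi_c\psi_d$, the monodromy there
is $T^{12}$ times the small factors of that fiber. The total power of
$T$ is $12-6(n-1)=-2j$.

The last assertion follows from Lemma~\ref{triple} and the description
of the disks.
\qed

\noindent
{\em Proof of Theorem~\ref{signature}.}\ \
(1) Take $m=n-1\ge5$, which is odd, and apply Theorem~\ref{transfer} to
relation (i). We have $2b+2=3m+7$ and $2b+2-j=13$. The result is a word
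of degree $(3m+7)/2$ with the following letters:
\[
\begin{array}{c|c|c|c}
\mbox{half-twists}&\mbox{size }3&\mbox{size }m-2&\mbox{size }m\\ \hline
(3m+7)m&m(m-2)&3m&13
\end{array}
\]
By (\ref{sig}) its signature is
\[
-(3m+7)m^2+7m(m-2)+3m\big((m-2)^2-2\big)+13(m^2-2)\ =\ m^2-8m-26\,.
\]
Let $\Lambda$ be the kernel of multiplication by $2(1-\omega)$. Then
$n=12$, $m=11$ and $g=10$. The word has $440+99+33+13=585$ letters and
signature $7$.
\vspace{1ex}

(2) Let $m=g+1$, and let $n=\nu^2$ be the least even square larger than
$m$. Then $n-m=O(g^{1/2})$. Take for $\Lambda$ the $\nu$-torsion of $E$.
Use relation (i) if $m$ is odd and relation (ii) if $m$ is even, and
forget strands until $m$ remain. Forgetting strands is a homomorphism of
pure braid groups. It sends full twist to full twist and each $T_U$ to
the twist along the same curve. So Theorem~\ref{transfer} applies, with
$2b+2=3n+4$ and $2b+2-j\in\{13,4\}$.

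The resulting factorization of $T_D^{\,b+1}$ becomes a word once we
apply (\ref{shrink}) to each non-trivial factor $T_U^2$ with $|U|$ even
and delete trivial factors. We count the letters.

All but $O(g^{3/2})$ small disks keep their three points, and each of
the others yields at most four half-twists. Consider next a large disk
for which no outside strand was forgotten. It now contains $m-2$ points
in case (i) and $m-1$ points in case (ii). In both cases this number is
odd. There are $O(g^{1/2})$ other large disks, and at most $13$ factors
$T_1^2$. Each of these yields one letter of size $m+O(1)$ and $O(g)$
half-twists. Including the $(3n+4)m$ half-twists of $P$, the word has
\begin{itemize}
\item $3g^2+O(g^{3/2})$ half-twists,
\item $g^2+O(g^{3/2})$ letters of size $3$,
\item $3g+O(g^{1/2})$ letters of size $g+O(1)$.
\end{itemize}
In (\ref{endo}) a letter of these three kinds contributes
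$-\frac12+O(g^{-1})$, $1+O(g^{-1})$ and $\frac g2+O(1)$ respectively.
This gives the stated values of $\tau$ and $e$. The limit follows from
$c_1^2=2e+3\tau$.
\vspace{1ex}

(3) Fix an integer $s$ and a word of positive signature from (1) or (2).
Put $Q=2(g+1)^2$ and concatenate $r\ge Q$ copies of the word. By
repeated use of (\ref{shrink}), reduce six letters of size larger than
$5$ to size $5$.

By (\ref{sig}), expanding a letter of size $3$ or $5$ completely into
half-twists lowers the signature by $7$ or $23$. The numbers $7x+23y$
with $0\le x<Q$ and $0\le y\le6$ cover all residues modulo $Q$, so we
can make the signature congruent to $s$ modulo $Q$. The total loss is
bounded independently of $r$. For large $r$ the signature is thus
$s+lQ$ with $l\ge1$. Appending $l$ standard words gives a simply
connected SLF of signature $s$. Its Euler number tends to infinity with
$r$.
\qed

\begin{remark}\rm
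1)\ \ Together with \cite{Oz} the theorem places the least genus of a
hyperelliptic SLF of positive signature between $4$ and $10$.\\[1ex]
2)\ \ Many copies of $M_g$ and one standard word give simply connected
examples with $c_1^2/c_2$ arbitrarily close to $11/4$. The
Bogomolov--Miyaoka--Yau line is $c_1^2/c_2=3$. We do not know how close
hyperelliptic SLF's can come to it, nor whether one of positive
signature can be holomorphic.
\qed
\end{remark}


\section{Fundamental groups of hyperelliptic SLF's}
If $r$ is an expression in generators $a_1^{\pm1},\ldots,a_p^{\pm1}$,
let $r^*$ be the same expression read backwards, without inverting the
generators. We call $r$ a \emph{palindrome} if $r^*=r$; the empty
expression is allowed. A finite presentation is \emph{palindromic} if
each relation equates two palindromes.

\begin{theorem}\label{groups}
Let $G$ have a palindromic presentation. Then for every sufficiently
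large even $g$ and every integer $s$ there is a hyperelliptic SLF $M$ of
genus $g$ with $\pi_1(M)\simeq G$ and $\tau(M)=s$.
\end{theorem}

We first translate the hypothesis. Let $W_0$ be the free product of
groups of order two with generators $z_0,\ldots,z_p$. Its even subgroup
is free on $a_i=z_iz_0$, $i\ge1$, and $z_0rz_0=(r^*)^{-1}$. For a
palindrome $r$ the element $rz_0$ is therefore an involution, and hence
conjugate to some $z_i$. So $G$ is the even subgroup of a group $W$
obtained from $W_0$ by finitely many relations $u_l=v_l$ between
involutions. After conjugation we may assume that each $v_l$ is one of
the $z_i$.

We use the model of Section~2 with $m=g+1$ odd. Let $R\ge72$ be a
constant, to be fixed below, and assume $m\ge R+4p$. Let
$y_1,\ldots,y_m$ be the meridians of $c_1,\ldots,c_m$ joined to $0$ by
segments. They form a basis of $\pi_1(D_0^*)\simeq\pi_1(U^*)$, where $0$
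is not marked. Define $\rho_0:\pi_1(U^*)\to W_0$ by
\[
(y_1,\ldots,y_m)\ \longmapsto\
(\underbrace{z_0,\ldots,z_0}_{m-4p},\,z_1,z_1,z_1,z_1,\ \ldots,\
z_p,z_p,z_p,z_p)\,.
\]
Since $m$ is odd, $\rho_0(\partial U)=z_0$.

\begin{lemma}\label{arcs}
There are finitely many arcs $\alpha_l\subset U$ whose relators,
together with the squares of the meridians, normally generate the kernel
of $\pi_1(U^*)\to W_0\to W$.
\end{lemma}
\pf
The squares, and the arcs joining consecutive points with equal entries,
account for $\ker\rho_0$. Now change the geometric basis by Hurwitz
moves. An adjacent pair of entries $(u,u)$ has trivial product, so it
can be moved anywhere without changing any entry. Moving it past an
entry $z$ in the other way turns it into $(zuz,zuz)$ and leaves $z$
unchanged. If one pair is set aside, every $z_i$ still occurs among the
remaining entries. Hence a suitable pair $(z_i,z_i)$ can be turned into
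$(u_l,u_l)$ and placed next to an entry $v_l$. In the new basis, the arc
between the two neighbouring points has a relator that maps to a
conjugate of $u_lv_l$. Take one such arc for each $l$.
\qed

\noindent
{\em Proof of Theorem~\ref{groups}.}\ \
Let $\rho:\pi_1(D^*)\to W$ be induced by $\kappa$ and $\rho_0$. It is
onto, and it kills the squares of the meridians and $\partial D$. Call a
letter \emph{admissible} if its relator lies in $\ker\rho$. As in
Lemma~\ref{pi1}, an admissible half-twist preserves $\rho$. So
conjugation by the group $A$ generated by the admissible half-twists
preserves admissibility. All letters of $K$ are admissible, because the
relator of $h_k$ maps under $\kappa$ to the square of a meridian, and
$\rho(\partial U_i)$ is conjugate to $z_0$.
\vspace{1ex}

We first realize the group. Like Korkmaz \cite{Ko2}, we impose relations
by adding conjugates of $K$. Let $t_l\in A$ be the half-twist along the
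copy of $\alpha_l$ in $U_1$, and put
\[
K_0\ =\ K\cdot\prod_l t_lKt_l^{-1}\,.
\]
Let $M$ be defined by any word of admissible letters that contains
$K_0$. We claim that the surjection $W(M)\to W$ is an isomorphism.

The relator of $h_k$ identifies the two lifts of $y_k$, so
$\pi_1(U_1^*)\to W(M)$ is onto. By Lemma~\ref{pi1}, both $L$ and
$t_lLt_l^{-1}$ induce the identity on $W(M)$. Hence so does
$t_lLt_l^{-1}L^{-1}=t_l(t_l')^{-1}$. Join $U_1$ to the base point by a
path that avoids $U_2$. On loops in $U_1$ this braid then acts as $t_l$,
which carries the meridian at one end of its arc to the meridian at the
other end. These two meridians are thus equal in $W(M)$, that is, the
relator of $t_l$ is trivial there. The claim now follows from
Lemma~\ref{arcs}, and Lemma~\ref{pi1} gives $\pi_1(M)\simeq G$.
\vspace{1ex}

The signature is additive under concatenation and $K$ has signature
$-4$. It therefore suffices to find a word of admissible letters with
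signature $5$.

For $i\le m$ let $D_i\subset D$ be the preimage of a thin neighbourhood
of the circular sector spanned by $0$ and $c_1,\ldots,c_i$. It is a disk
with $2i$ marked points and contains the arcs of $h_1,\ldots,h_i$. We
take these disks nested. The image of $\pi_1(D_R^*)$ in $W$ has order
two. So all letters supported in $D_R$ are admissible, and
$B(D_R)\subset A$.

Choose a disk $V\subset D_{36}$ with $|V|=3$. The braid
\[
w_0\ =\ h_1\cdots h_{36}\,T_V^{-6}\ \in\ B(D_{36})
\]
has exponent sum zero, so it is a product of some number $\ell$ of
commutators in $B(D_{36})$. Up to homeomorphism these data do not depend
on $m$ or $R$. We put $R=72(\ell+1)$.

Let $U'\subset U_1\cap D_R$ be a thin disk around the $R$ points of
$U_1$ over $c_1,\ldots,c_R$. Choose $\beta\in B(D_R)$ with
$\beta(D_{36})\subset U'$. Since $|U'|=72(\ell+1)$, there is
$F\in B(U')$ such that the disks $F^i\beta(D_{36})$, $0\le i\le\ell$,
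are disjoint. By Lemma~\ref{BIP} in the appendix,
$w=\beta w_0\beta^{-1}$ is a product of two commutators in $H=B(U')$.
Now $H\subset A\cap B(U_1)$. By Lemma~\ref{handles} with $b=2$ and
$c=1$,
\[
w\,T_D^3\ =\ (wL^6)\,(T_1^2)^3\,(T_2^2)^3
\]
is a product of admissible half-twists and six admissible letters of
size $m$. Write $K=h_1\cdots h_{36}K'$. Then
\[
T_D^4\ =\ (w\,T_D^3)\cdot\beta\,(T_V^2)^3K'\,\beta^{-1}
\]
is a word of admissible letters. Besides half-twists it has eight
letters of size $m$ and three of size $3$. By (\ref{sig}) its signature
is $-8m^2+8(m^2-2)+21=5$.
\qed

Call a finitely presented group \emph{reversible} if some automorphism
inverts every element of a finite generating set.

\begin{corollary}\label{cor.groups}
Each of the following is the fundamental group of hyperelliptic SLF's of
every signature:
\begin{enumerate}
\item a suitable central extension of any given reversible group;
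\item $\Gamma\times\Gamma$, for any finitely presented group $\Gamma$
with $H_1(\Gamma,\gz)=H_2(\Gamma,\gz)=0$.
\end{enumerate}
In particular, there is a hyperelliptic SLF whose fundamental group
contains every finitely presented group.
\end{corollary}
\pf
(1) Let $G=\langle a_1,\ldots,a_p\mid r_1,\ldots,r_q\rangle$ have an
automorphism inverting the $a_i$. Then also $r_l^*=1$ in $G$. Let
$\hat G$ have the same generators and the palindromic relations
$r_lr_l^*=1$ and $r_la_ir_l^*=a_i$. These hold in $G$ and make the $r_l$
central. So $\hat G\to G$ is a central extension.

(2) Let $G=\Gamma\times\Gamma$ and let $\iota$ exchange the factors. It
inverts the elements $d(\gamma)=(\gamma,\gamma^{-1})$. We have
$d(\gamma)d(\delta)d(\gamma^{-1}\delta^{-1})=([\gamma,\delta],1)$, and
$\Gamma$ is perfect. So finitely many $a_i=d(\gamma_i)$ generate $G$.
Write $(\gamma_i,1)$ as a product $x_i$ of commutators of expressions in
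the $a_k$. Then $a_i=x_i\,\iota(x_i)^{-1}=x_ix_i^*$ in $G$. Adding these
palindromic relations to $\hat G$ gives a perfect central extension of
$G$. Since $H_1(G)=H_2(G)=0$, it equals $G$.

For the last statement take a finitely presented acyclic group $\Gamma$
that contains all finitely presented groups \cite{BDM}.
\qed

The next proposition shows that reversibility is necessary, and that the
central extension in (1) cannot always be avoided.

\begin{proposition}
If $M$ is a hyperelliptic SLF of genus $g\ge2$, then $\pi_1(M)$ is
reversible. For all $a,b,c\in H^1(M,\rz)$ the classes $a\cup b$ and
$a\cup c$ are linearly dependent. In particular
$\pi_1(M)\not\simeq\gz^n$ for $n\ge3$.
\end{proposition}
\pf
By \cite[Thm.~1.2]{ST1} the involution $\iota$ extends over $M$, and
$M/\iota$ arises from a rational surface by contracting disjoint
$(-2)$-spheres. Put the base point at a fixed point in a fiber $\Sigma$.
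Then $\iota$ inverts a generating set of $\pi_1(\Sigma)$, namely the
loops over a system of arcs leading to the other branch points. As
$\pi_1(\Sigma)\to\pi_1(M)$ is onto, $\pi_1(M)$ is reversible and
$\iota$ acts as $-1$ on $H^1(M,\rz)$.

The classes $a\cup b$ and $a\cup c$ are therefore invariant, and they
span an isotropic subspace of $H^2(M/\iota,\rz)$. The intersection form
of $M/\iota$ is non-degenerate with $b_2^+=1$, so this subspace has
dimension at most one. For the last claim use that
$H^2(\pi_1(M),\rz)\to H^2(M,\rz)$ is injective.
\qed
\vspace{3ex}


\addcontentsline{toc}{section}{Appendix: Displaceable subgroups}
\noindent
{\Large\bf Appendix: Displaceable subgroups}
\vspace{1.5ex}

\noindent
The following lemma is due to Burago, Ivanov and Polterovich \cite{BIP}.
We include the short proof.

\begin{lemma}\label{BIP}
Let $H_0\subset H$ be groups and $F\in H$. Assume that the subgroups
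$F^iH_0F^{-i}$, $0\le i\le\ell$, commute pairwise. Then every product of
$\ell$ commutators in $H_0$ is a product of two commutators in $H$.
\end{lemma}
\pf
Write $x^{(i)}=F^ixF^{-i}$. Let $w=\gamma_1\cdots\gamma_\ell$ with
commutators $\gamma_i$ of $H_0$, and put
$a=\prod_{i=0}^{\ell-1}(\gamma_{i+1}\cdots\gamma_\ell)^{(i)}$. Computing
separately in each of the commuting subgroups, we get
\[
aFa^{-1}F^{-1}\ =\ w\cdot\Big(\prod_{i=1}^{\ell}\gamma_i^{(i)}\Big)^{-1}.
\]
A product of commutators taken from pairwise commuting subgroups is a
single commutator. So $w$ is a product of two.
\qed

\begin{thebibliography}{ABKP}\small

\bibitem[ABKP]{ABKP} J.~Amor\'os, F.~Bogomolov, L.~Katzarkov, T.~Pantev:
{\sl Symplectic Lefschetz fibrations with arbitrary fundamental groups},
J.\ Differential Geom.\ 54 (2000), 489--545.

\bibitem[BDM]{BDM} G.~Baumslag, E.~Dyer, C.~F.~Miller III: {\sl On the
integral homology of finitely presented groups}, Topology 22 (1983),
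27--46.

\bibitem[BH]{BH} R.~\.I.~Baykur, N.~Hamada: {\sl Lefschetz fibrations
with arbitrary signature}, J.\ Eur.\ Math.\ Soc.\ 26 (2024), 2837--2895.

\bibitem[BIP]{BIP} D.~Burago, S.~Ivanov, L.~Polterovich: {\sl
Conjugation-invariant norms on groups of geometric origin}, Adv.\ Stud.\
Pure Math.\ 52 (2008), 221--250.

\bibitem[Ca]{Ca} C.~Cadavid: {\sl On a remarkable set of words in the
mapping class group}, thesis, University of Texas at Austin 1998.

\bibitem[Ch]{Ch} Z.~Chen: {\sl On the geography of surfaces. Simply
connected minimal surfaces with positive index}, Math.\ Ann.\ 277
(1987), 141--164.

\bibitem[En]{En} H.~Endo: {\sl Meyer's signature cocycle and
hyperelliptic fibrations}, Math.\ Ann.\ 316 (2000), 237--257.

\bibitem[GS]{GS} R.~Gompf, A.~Stipsicz: {\sl 4-manifolds and Kirby
calculus}, Amer.\ Math.\ Soc.\ 1999.

\bibitem[Hi]{Hi} F.~Hirzebruch: {\sl Chern numbers of algebraic
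surfaces: an example}, Math.\ Ann.\ 266 (1984), 351--356.

\bibitem[Ko1]{Ko1} M.~Korkmaz: {\sl Noncomplex smooth 4-manifolds with
Lefschetz fibrations}, Int.\ Math.\ Res.\ Not.\ 2001, 115--128.

\bibitem[Ko2]{Ko2} M.~Korkmaz: {\sl Lefschetz fibrations and an
invariant of finitely presented groups}, Int.\ Math.\ Res.\ Not.\ 2009,
1547--1572.

\bibitem[LLS]{LLS} J.~Li, Y.~Li, H.-Y.~Sun: {\sl Symplectic isotopy of
nodal plane curves and fillings of transverse links}, arXiv:2612.45384.

\bibitem[Ma]{Ma} Y.~Matsumoto: {\sl Lefschetz fibrations of genus two: a
topological approach}, in: Topology and Teichm\"uller spaces, World
Scientific 1996, 123--148.

\bibitem[Oz]{Oz} B.~Ozbagci: {\sl Signatures of Lefschetz fibrations},
Pacific J.\ Math.\ 202 (2002), 99--118; cited from arXiv:math/9809178.

\bibitem[Pe]{Pe} U.~Persson: {\sl Chern invariants of surfaces of
general type}, Compositio Math.\ 43 (1981), 3--58.

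\bibitem[ST1]{ST1} B.~Siebert, G.~Tian: {\sl On hyperelliptic
$C^\infty$-Lefschetz fibrations of four-manifolds}, Commun.\ Contemp.\
Math.\ 1 (1999), 255--280; cited from arXiv:math/9903006.

\bibitem[ST2]{ST2} B.~Siebert, G.~Tian: {\sl On the holomorphicity of
genus two Lefschetz fibrations}, Ann.\ of Math.\ 161 (2005), 959--1020.

\bibitem[Xi]{Xi} G.~Xiao: {\sl An example of hyperelliptic surfaces with
positive index}, Northeast.\ Math.\ J.\ 2 (1986), 255--257.

\end{thebibliography}
\end{document}
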